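\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\KK}{\mathbf K}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\title{The Wiegold conjecture in bounded rank, for six or more generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

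\begin{abstract}
We show that $\Aut(F_n)$, $n\ge6$, is transitive on the generating $n$-tuples of all but finitely many finite simple groups of Lie type of any given rank. The characteristic is arbitrary. The key step is a theorem of Burnside type: for $n\ge4$, a representation of $F_n$ in positive characteristic that has finite image on every proper free factor has finite image.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Generating tuples of simple groups}
A conjecture of Wiegold predicts that, for $n\ge3$, any two generating $n$-tuples of a finite simple group $S$ are related by Nielsen transformations and an automorphism of $S$. Equivalently, $\Out(F_n)$ should be transitive on the normal subgroups of $F_n$ with quotient $S$. A stronger form omits the automorphism and says that the product replacement graph of $S$ is connected. See \cite{Lub} for a survey.

Garion and Glasner \cite{GG} proved an infinite counterpart: for a Tarski monster and $n\ge4$, the corresponding action is highly transitive. Their model was Gilman's work \cite{Gil} on finite groups. In a Tarski monster every generating tuple contains a generating pair. In a finite simple group, making even one generator redundant is the whole difficulty. We overcome it in bounded rank.

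\begin{theorem}\label{thm:main}
For every $r$ there is a constant $C(r)$ with the following property. If $S$ is a finite simple group of Lie type of rank at most $r$, $|S|\ge C(r)$ and $n\ge6$, then $\Aut(F_n)$ is transitive on the generating $n$-tuples of $S$.
\end{theorem}

\subsection{Notation}
We identify $\rho\in\Hom(F_n,G)$ with the tuple $(x_1,\dots,x_n)$ of images of a basis. The set of generating tuples is $V_n(G)$, and $\bar V_n(G)=V_n(G)/\Aut(G)$. A tuple in an algebraic group is \emph{dense} if it generates a Zariski dense subgroup. We write $L^\circ$ for the identity component of an algebraic group $L$ and $R_u(L)$ for its unipotent radical. We often use Schur's theorem that finitely generated linear torsion groups are finite.

\subsection{The main theorems}
Gilman showed that for $n\ge4$ the group $\Out(F_n)$ induces an alternating or symmetric group on one of its orbits in $\bar V_n(S)$. So Theorem \ref{thm:main} yields the finite version of the theorem of Garion and Glasner.

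\begin{corollary}
For $S$ and $n$ as in Theorem \ref{thm:main}, $\Out(F_n)$ induces the alternating or the symmetric group on $\bar V_n(S)$.
\end{corollary}

We deduce Theorem \ref{thm:main} from a statement about algebraic groups.

\begin{theorem}\label{thm:dense}
Let $G$ be an adjoint simple algebraic group over an algebraically closed field of any characteristic. For $n\ge6$, the $\Aut(F_n)$-orbit of every dense tuple is Zariski dense in $G^n$.
\end{theorem}

To enlarge an orbit closure, one multiplies a generator by elements of the algebraic group generated by the others. This gives nothing when all those groups are finite. The next theorem excludes that case, and it is also the main tool in the other cases.

\begin{theorem}\label{thm:burn}
Let $n\ge4$ and let $\rho$ be a finite dimensional representation of $F_n$ over a field of characteristic $p>0$. If every proper free factor has finite image, then $\rho(F_n)$ is finite.
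\end{theorem}

\subsection{Earlier work on the Wiegold conjecture}
Gilman \cite{Gil} proved the conjecture for $\mathrm{PSL}_2(\F_p)$, and Evans \cite{Ev} for $\mathrm{PSL}_2(\F_{2^m})$ and the Suzuki groups. Avni and Garion \cite{AG} proved transitivity in rank $r$ for $n\ge c(r)$. In characteristic zero, redundancy of dense tuples was proved by Cantat, Dupont and Martin-Baillon \cite{CDM} and by Cohen and Vigdorovich \cite{CV}, again for $n$ large in terms of the group. The preprint \cite{NO} studies compact groups, including unitary representations that are finite on proper free factors.

Closest to our method is Hanany's theorem \cite[Theorem 1.2]{Han}: for $n\ge3$, $\Inn(F_n)$ has virtually unipotent image in every finite dimensional complex representation of $\Aut(F_n)$. He deduces that, for a fixed type, only finitely many simple groups over prime fields are characteristic quotients of $F_n$. We use his theorem in Section \ref{sec:finite}. The family of curves in Section \ref{sec:ineq} is the one in his proof, which builds on \cite{BPS}.

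Hanany's argument needs a finite orbit of representations. In Theorem \ref{thm:burn} the orbit may be infinite. We use harmonic maps only to prove an inequality about finite groups, and then show that this inequality strictly decreases an $\Aut(F_n)$-invariant volume attached to the orbit closure.

\section{Preliminary results}

Throughout Sections 2--4, $k$ is a finite field with the trivial absolute value.

\subsection{Weights}
We write absolute values logarithmically, $v=\log|\cdot|$. A \emph{weight} is the logarithm of an ultrametric norm. We use the following facts, for which see \cite[Part 1]{BE}.

Any two weights on a finite dimensional space over a spherically complete field have a common orthogonal basis. The $\ell^1$ and $\ell^2$ norms of their difference on this basis define metrics $d_1$ and $d_2$, and $d_2$ is CAT(0). Extension of scalars is isometric. Neither metric increases on passing to a subspace, to a quotient, or to the graded space of a flag. If two weights differ by at most $C$, restriction to a subspace of codimension $j$ changes $d_1$ by $O(jC)$ and $d_2^2$ by $O(jC^2)$.

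Over $k$ a weight $w$ is just a filtration by the \emph{sublevels} $\{w\le r\}$. The weights form a cone with apex the zero weight $o$. We write $\det(w|U)$ for the sum of the values of $w$ on an orthogonal basis of $U$.

\subsection{Barycentres}
The barycentre of points $w_\beta$ with probabilities $t_\beta$ is the minimizer of $\sum t_\beta d_2(\cdot,w_\beta)^2$. For weights over $k$ it is the Harder--Narasimhan filtration of the multifiltered space \cite{Cor}. This description also makes sense in infinite dimension.

\begin{lemma}\label{lem:bar}
Let $w_\beta$ be finitely many weights with finite dimensional sublevels on a $k$-space $M$, and let $t_\beta$ be probabilities. There is a weight $\bar w$ on $M$, with finite dimensional sublevels $M_r$, such that:
\begin{enumerate}
\item If $U\supset M_r$ is finite dimensional, the barycentre of the $w_\beta|U$ is at least $\bar w|U$, and equals $\bar w$ on $M_r$.
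\item $\det(\bar w|M_r)=\sum t_\beta\det(w_\beta|M_r)$.
\item If $T:M\to M'$ is linear and $w'_\beta\circ T\le w_\beta+c$ for all $\beta$, then $\bar w'\circ T\le\bar w+c$.
\item If $M$ is an algebra and $w_\beta(fg)\le w_\beta(f)+w_\beta(g)$ for all $\beta$, then $M_rM_s\subset M_{r+s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $U\mapsto\sum t_\beta\det(w_\beta|U)-r\dim U$ is submodular, and it is nonpositive on only finitely many subspaces. Let $M_r$ be its largest minimizer. It is the step of slopes at most $r$ in the Harder--Narasimhan filtration of every finite dimensional $U\supset M_r$. So (1)--(3) are the usual properties of that filtration. Part (4) follows from (3) and the tensor product theorem of Faltings--W\"ustholz and Totaro: over a perfect field, the Harder--Narasimhan filtration of a tensor product is the tensor product of the filtrations (see \cite{Tot,Cor}).
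\end{proof}

\subsection{Vandermonde determinants}
Let $K/k$ be a function field and let $v_1,\dots,v_l$ be pairwise inequivalent discrete absolute values on $K$. For $a\in\R^l$ put $\chi_a=\max_j(v_j+a_j)$. A sequence of finite dimensional subspaces $B\subset K$ is \emph{F\o lner} if $\dim(B\cap fB)/\dim B\to1$ for each $f\in K^\times$. The points in part (1) below are Fekete points, as in \cite{BE}.

\begin{lemma}\label{lem:vand}
Let $B\subset K$ have basis $f_1,\dots,f_D$, and put $\Phi(a)=\det(\chi_a|B)$.
\begin{enumerate}
\item The function $\Phi$ is convex. There are embeddings $\iota_1,\dots,\iota_D$ of $K$ in a spherically complete field $\KK$, with $\iota_i$ inducing some $v_{j(i)}$, such that $\log|\det(\iota_if_{i'})|=\Phi(0)$. The numbers $\#\{i:j(i)=j\}$ form a subgradient of $\Phi$ at $0$.
\item Along a F\o lner sequence, all subgradients of $\Phi$ at points of a fixed bounded set agree up to $o(D)$.
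\item Let $p_j,q_j$ be weights on $K_{v_j}^d$ with $d_2(p_j,q_j)^2\le d$. Put $p=\max p_j$ and $q=\max q_j$ on $K^d$. Along a F\o lner sequence,
$$d_2(p|B^d,q|B^d)^2\le(1+o(1))\,dD.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The diagonal map $(B,\chi_a)\to\bigoplus_j(K,v_j+a_j)$ is an isometry of $k$-spaces, and so is its $D$-th tensor power. Let $\Delta$ be the antisymmetrization of $f_1\otimes\dots\otimes f_D$. Then
$$\Phi(a)=\max_{j(1),\dots,j(D)}\Big((v_{j(1)}\otimes\dots\otimes v_{j(D)})(\Delta)+\sum_ia_{j(i)}\Big).$$
Take a term that is maximal at $a=0$. Since $k$ is perfect, the graded ring of this tensor norm on $K^{\otimes D}$ is reduced, so the norm equals its spectral radius. Its value at $\Delta$ is therefore attained by a multiplicative seminorm that it dominates. This seminorm restricts to $v_{j(i)}$ on the $i$-th factor, because that factor is a field. Embed its residue field in $\KK$.

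(2) Suppose the cosets $a_j+v_j(K^\times)$ are disjoint. Then $\partial_j\Phi(a)$ counts the vectors of an orthogonal basis whose weight lies in the $j$-th coset. By weak approximation, each $\lambda$ in the lattice $\prod v_j(K^\times)$ equals $(v_j(f))_j$ for some $f$. Then $\chi_{a+\lambda}|B\cong\chi_a|fB$, so $\nabla\Phi(a+\lambda)=\nabla\Phi(a)+o(D)$. By convexity $\Phi$ is affine up to $o(D)$ on bounded sets, and (2) follows. Call the common approximate gradient $\mu$. We have $\sum\mu_j=D$.

(3) By weak approximation a single basis $e_1,\dots,e_d$ of $K^d$ is orthogonal for all the $p_j$ and $q_j$. The spaces $B^d$ and $\bigoplus Be_i$ share a subspace of codimension $o(D)$, so we may use the latter. On $Be_i$ the two weights are $\chi_a$ and $\chi_b$, where $a_j=p_j(e_i)$ and $b_j=q_j(e_i)$. Along a generic path, $\chi_a|B$ moves with squared speed $\sum_j\partial_j\Phi(a)\dot a_j^2$. Hence the squared distance on $Be_i$ is at most $\sum_j\mu_j(a_j-b_j)^2+o(D)$. Sum over $i$.
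\end{proof}

\subsection{Volumes}\label{sec:vol}
Let $A$ be a normal, finitely generated, geometrically integral $k$-algebra of dimension $\delta\ge1$. Let $\deg$ be the degree with respect to some generators. A \emph{model} is a normal projective compactification of $\operatorname{Spec}A$. For a real Weil divisor $Z$ on a model, put $\vol Z=\limsup\delta!\,h^0(\lfloor rZ\rfloor)/r^\delta$. We need two standard facts; see \cite{LM,KK}.

\smallskip
\noindent\textbf{(V1)} (Fujita approximation.) Let $B_r$ be the sublevels of a weight on $A$ lying between $C^{-1}\deg-C$ and $C\deg$, with $B_rB_s\subset B_{r+s}$. Then $\dim B_r\sim(\bar\nu r)^\delta/\delta!$ for some $\bar\nu>0$. For each $\epsilon>0$ there are a model, a constant $c_\epsilon$, and an effective ample rational divisor $\Theta$ whose support is the boundary, such that
$$H^0(\lfloor r\Theta\rfloor)\subset B_{r+c_\epsilon},\qquad(1-\epsilon)\bar\nu^\delta\le\Theta^\delta\le\bar\nu^\delta.$$
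One embeds $\operatorname{Spec}A$ by $B_j$ for large $j$, normalizes the closure, and divides the hyperplane at infinity by $j$. In particular the generators of $A$ have poles bounded by $2C\Theta$, independently of $\epsilon$.

\smallskip
\noindent\textbf{(V2)} (Khovanskii--Teissier.) If $Z$ is effective and $\Theta$ is ample, then
$$(\vol Z)^{1/\delta}\le\frac{Z\cdot\Theta^{\delta-1}}{\Theta^\delta}\,(\Theta^\delta)^{1/\delta}.$$

\section{An inequality for finite groups}\label{sec:ineq}

\subsection{Energy on the fibres}
The next lemma is a local form of the Siu--Sampson identity, as extended to buildings by Gromov and Schoen \cite[\S7]{GS}.

\begin{lemma}\label{lem:sub}
Let $Y\to\Omega$ be a holomorphic family of compact Riemann surfaces over a Riemann surface, and give $Y$ a K\"ahler metric. Let $u$ be a harmonic map from $Y$ to the weights on a finite dimensional $k$-space. Then the energy of $u$ on the fibre over $s$ is a subharmonic distribution in $s$.
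\end{lemma}

\begin{proof}
A bounded part of the target is, after scaling, a small ball about a vertex in a locally finite Euclidean building. By \cite{GS}, in particular Theorem 6.4 there, $u$ is locally Lipschitz, and off a closed set of Hausdorff codimension at least two it is locally a harmonic map $(u_j)$ to a flat. Moreover there are cutoffs $\psi_i$, vanishing near this set and tending to $1$ off it, with $\int|\nabla\nabla u||\nabla\psi_i|\to0$ locally.

Put $\eta=i\sum\partial u_j\wedge\bar\partial u_j$. The forms $i\partial\bar\partial u_j$ are primitive, so on the regular set
$$i\partial\bar\partial\eta=-\sum(i\partial\bar\partial u_j)^2=c\,|\partial\bar\partial u|^2\,d\!\vol,\qquad|d\eta|\le C|\partial\bar\partial u|,$$
with $c>0$. The current $d\eta$ has no singular part, by the codimension bound. Apply Stokes' theorem with $\psi_i\phi^2$, for a test function $\phi$. This shows first that $\partial\bar\partial u$ is locally square integrable, and then that $i\partial\bar\partial\eta\ge0$ as a current. Integrate over the fibres.
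\end{proof}

\subsection{Moving one puncture}
Let $\Sigma$ be a disc with $m+1\ge3$ punctures and a base point on its boundary. A simple closed curve $\beta$ around two punctures gives a splitting $\pi_1\Sigma=O_\beta*_\Z I_\beta$. Here $O_\beta$ is the fundamental group of the outside, which contains the base point, and $I_\beta$ is that of the inside.

\begin{proposition}\label{prop:ineq}
Let $Q$ be a finite quotient of $\pi_1\Sigma$. There is a finite list of such curves $\beta$, with probabilities $t_\beta$, having the following property. Let $p_\beta,q_\beta$ be weights on a finite dimensional $kQ$-module, fixed by $O_\beta$ and $I_\beta$ respectively. Then the barycentre $b$ of the $p_\beta$ satisfies
$$d_2(b,\Fix Q)^2\le\frac1m\sum t_\beta\,d_2(p_\beta,q_\beta)^2.$$
\end{proposition}

\begin{proof}
\emph{The family.} Put the punctures at $1,\dots,m$ and at a moving point $s\in\C$. The homomorphism $\pi_1\Sigma\to Q$ has a finite orbit under the resulting monodromy. Its stabilizer defines a connected cover of $\C\setminus\{1,\dots,m\}$, of degree $e$ say. Each end over a point $i\le m$ gives a curve $\beta$ around $s$ and $i$. Let $e_\beta$ be the degree of this end and put $t_\beta=e_\beta/(me)$.

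Fix $\kappa>0$ and let $L$ be large. Let $\Omega$ be the part of the cover where $|s-i|\ge\exp(-L)$ for all $i$ and $|s|\le R:=\exp(\kappa L)$. There is a smooth K\"ahler $Q$-cover $Y\to\Omega\times\mathbf P^1$, branched along the disjoint sections $z=1,\dots,m,s,\infty$, which is trivial over the section $z=3R$. For an equivariant map $u$ on $Y$, let $E_u(s)$ be its energy on the fibre divided by $|Q|$. Put $\ell_\beta=d_2(p_\beta,q_\beta)$.

\emph{A harmonic map on the base.} Let $h$ be the harmonic map on $\Omega$ that equals $p_\beta$ on the circle bounding the end $\beta$, and equals $o$ on the circles $|s|=R$. Outside a fixed compact set, $\Omega$ consists of cylinders of lengths $L+O(1)$ and $\kappa L+O(1)$. So $h$ has energy $O(1/L)$. Comparison with maps that are geodesic along the cylinders shows that, on compact sets, $h$ tends to the minimizer of
$$\sum e_\beta d_2(\cdot,p_\beta)^2+(e/\kappa)\,d_2(\cdot,o)^2.$$
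This minimizer is $\tau b$, where $\tau=m\kappa/(1+m\kappa)$.

Fix a smooth probability measure $\mu_0$ of compact support, independent of $L$. Seen from $\mu_0$, the circle of the end $\beta$ likewise has harmonic measure $\tau t_\beta+o(1)$. Sweep $\mu_0$ to a smooth probability measure $\mu$ on a thin collar of $\partial\Omega$. Then $\int E\,d\mu_0\le\int E\,d\mu$ for all subharmonic $E$.

\emph{A competitor.} Near the circle of the end $\beta$, define an equivariant map on $Y$ as follows. It equals $q_\beta$ for $|z-i|\le2|s-i|$, equals $p_\beta$ for $|z-i|\ge1/2$, and is geodesic in $\log|z-i|$ in between. The invariance of $p_\beta$ and $q_\beta$ makes it well defined. Its fibre energy is $(2\pi+o(1))\ell_\beta^2/L$. Scale it down to $o$ by a cutoff in $s$, and use $o$ over the rest of $\Omega$.

Now replace this map by $h(s)$ on $|z|\ge3R$, interpolating geodesically on $2R\le|z|\le3R$. This is legitimate because the values of $h$ are fixed by the boundary loop of $\Sigma$. Call the result $v$. If the collar is thin enough,
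\begin{equation}\label{eq:upper}
L\int E_v\,d\mu\le2\pi\tau\sum t_\beta\ell_\beta^2+o(1).
\end{equation}

\emph{A harmonic map on $Y$.} Let $\vartheta$ be a smooth nonnegative $(1,1)$-form of mass one on $3R<|z|<4R$, obtained by rescaling a fixed radial form. View $\mu$ as a $(1,1)$-form, and take a K\"ahler form $\omega_0$ on $Y$. Let $u$ be the harmonic map with the boundary values of $v$, for the K\"ahler form $\mu+\Lambda\vartheta+\epsilon\omega_0$. It is equivariant by uniqueness.

On a complex surface the energy is linear in the K\"ahler form. So minimality gives
$$\int E_u\,d\mu+\Lambda\int\big(\mathrm{energy}(u(\cdot,z))-\mathrm{energy}(h)\big)\,\vartheta(z)\le\int E_v\,d\mu+O(\epsilon).$$
By strict convexity of energy, the second integrand bounds a positive multiple of the squared $L^2$ distance from $u(\cdot,z)$ to $h$. For each $L$ we may therefore choose $\epsilon$ and $\Lambda$ so that $u$ is as close to $h$ as we wish, in $L^2(\mu_0\otimes\vartheta)$. By Lemma \ref{lem:sub}, we may also arrange that the bound \eqref{eq:upper} holds for $L\int E_u\,d\mu_0$.

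\emph{The lower bound.} The function $f=d_2(u,\Fix Q)$ descends to $\Omega\times\mathbf P^1$ and has fibre energy at most $E_u$. The barycentre of $u$ on a large, fixed, connected, $Q$-invariant part of a fibre is fixed by $Q$. By the Poincar\'e inequality, the mean of $f$ over $\mu_0$ and a fixed annulus is thus $O(L^{-1/2})$. Its mean over $\mu_0\otimes\vartheta$ is $\tau\,d_2(b,\Fix Q)+o(1)$. The cylinder between the two annuli has length $\kappa L+O(1)$, so
$$L\int E_u\,d\mu_0\ge\frac{2\pi\tau^2}{\kappa}\,d_2(b,\Fix Q)^2-o(1).$$
Letting $L\to\infty$ proves the inequality with constant $\kappa/\tau=1/m+\kappa$. Let $\kappa\to0$.
\end{proof}

\section{Representations that are finite on free factors}

Suppose that $\rho$ is a counterexample to Theorem \ref{thm:burn}.

\subsection{The volume of a splitting}
Passing to a composition factor, we may assume that $\rho$ is absolutely irreducible. The torsion elements of a finitely generated linear group have bounded order. So the images of the proper free factors have a common finite exponent, and this is a closed condition on $\rho$. Take the closure over $\F_p$ of the orbit of $\rho$, and replace $\rho$ by the generic point of a component containing it. It is still an absolutely irreducible counterexample.

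Let $K$ be the field generated by the coefficients of the characteristic polynomials of $\rho(F_n)$. Let $A$ be the normalization of the ring they generate; it is finitely generated \cite{Don}. Let $k$ be the field of constants of $K$. By Schur's theorem $\delta=\dim A\ge1$.

Let $V$ and $M$ be the spans of $\rho(F_n)$ over $K$ and over $A$, with $F_n$ acting by left multiplication. The trace form shows that $d=\dim_KV$ is finite and that $M$ is a finite $A$-module. Choose a basis of $V$ so that $A^d\subset M\subset f_0^{-1}A^d$ for some $f_0\in A$. The stabilizer of our component has finite index in $\Aut(F_n)$, and it acts compatibly on $A$ and $V$.

View $F_n$ as the fundamental group of a sphere with $n+1$ punctures. A curve $\alpha$ around two punctures gives a splitting $F_n=H_\alpha*_\Z J_\alpha$. The vertex groups are free factors of ranks $n-1$ and $2$, so their images are finite. For a discrete absolute value $v$ of $K$, define
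$$\ell_\alpha(v)=d^{-1/2}\min d_2(p,q),$$
where $p$ and $q$ range over the weights on $V\otimes K_v$ fixed by $H_\alpha$ and by $J_\alpha$ respectively. The minimum is attained, since the fixed sets are subcomplexes of a building. It is homogeneous in $v$. It is unchanged by extension of the valued field, because nearest point projection to the smaller building is equivariant and $1$-Lipschitz.

Each $g\in F_n$ moves an optimal $p$ by at most $C_g\ell_\alpha(v)$. This bounds its eigenvalues. Hence for every $f\in A$,
\begin{equation}\label{eq:proper}
v(f)\le C_f\,\ell_\alpha(v)\qquad\text{for all }v.
\end{equation}
On a model with boundary components $E_j$, put $Z_\alpha=\sum\ell_\alpha(-\ord_{E_j})E_j$. Define
$$\nu_\alpha=\inf_{\text{models}}(\vol Z_\alpha)^{1/\delta}.$$
By \eqref{eq:proper}, all coefficients of $Z_\alpha$ are positive and $\nu_\alpha>0$. The splittings lie in one $\Aut(F_n)$-orbit, so $\nu_\alpha$ takes finitely many values. Fix $\alpha$ for which $\nu=\nu_\alpha$ is largest. We shall find a model on which $(\vol Z_\alpha)^{1/\delta}<\nu$.

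\subsection{Averaging the neighbouring splittings}
Apply Proposition \ref{prop:ineq} to $H_\alpha\to\rho(H_\alpha)$, with $m=n-2$. Each resulting curve $\beta$ gives a splitting of $F_n$ of the same kind as $\alpha$, with
$$H_\beta=\langle O_\beta,J_\alpha\rangle,\qquad J_\beta=I_\beta.$$
For each $\beta$ choose a model with $(\vol Z_\beta)^{1/\delta}\le5\nu/4$. Scale its boundary absolute values $v_j$ so that $\ell_\beta(v_j)=1$, and choose optimal pairs $p_j,q_j$. Put
$$\chi_\beta=\max v_j\ \text{ on }A,\qquad p_\beta=\max p_j,\quad q_\beta=\max q_j\ \text{ on }M.$$
The sublevels of $\chi_\beta$ are the spaces $H^0(\lfloor rZ_\beta\rfloor)$. The weights $p_\beta$ and $q_\beta$ differ by a bounded amount from $\chi_\beta$ applied to coordinates.

Apply Lemma \ref{lem:bar} to the $\chi_\beta$, and call the sublevels $B_r$. By (V1), $\dim B_r\sim(\bar\nu r)^\delta/\delta!$. In particular $(B_r)$ is F\o lner, and the averaged weight has mean $(\frac\delta{\delta+1}+o(1))r$ on $B_r$. On any subspace of the same dimension, the mean of $\chi_\beta$ is at least $(\frac\delta{\delta+1}-o(1))\,r\bar\nu/(5\nu/4)$, by the bound on its sublevels. So Lemma \ref{lem:bar}(2) gives
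\begin{equation}\label{eq:nubar}
\bar\nu\le5\nu/4.
\end{equation}

Apply Lemma \ref{lem:bar} also to the $p_\beta$, obtaining a weight $P$ on $M$ with sublevels $S_r$. By part (3), $P$ is fixed by $J_\alpha$, and for some constant $c>0$,
$$B_{r-c}^d\subset S_r\subset f_0^{-1}B_{r+c}^d,\qquad U_r:=\sum_{g\in H_\alpha}gS_r\subset S_{r+c}.$$
Thus $\dim U_r\sim\dim S_r\sim d\dim B_r$. Let $b_r$ be the barycentre of the $p_\beta|U_r$. Proposition \ref{prop:ineq} and Lemma \ref{lem:vand}(3) give a weight $\xi_r$ on $U_r$, fixed by $H_\alpha$, with
\begin{equation}\label{eq:gain}
d_2(b_r,\xi_r)^2\le\frac{1+o(1)}{n-2}\,\dim S_r.
\end{equation}

\subsection{Returning to absolute values}
The weights in \eqref{eq:gain} are only $k$-linear. We now convert them into weights of the kind that define $\ell_\alpha$.

Fix small $\eta,\epsilon>0$, and take $\Theta=\sum h_jE_j$ from (V1). Below, $C$ denotes constants independent of $\eta$, $\epsilon$ and $R$, and $R$ tends to infinity first. Put $u_j=-\ord_{E_j}/h_j$. Let $\psi$ be $\max u_j$, applied to coordinates on $V$. Put
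$$T_r=H^0(\lfloor r\Theta\rfloor)^d,\qquad D=h^0(\lfloor R\Theta\rfloor),\qquad R'=(1+\eta)R.$$
After enlarging $c_\epsilon$, we have $P\le\psi+c_\epsilon$ on $A^d$.

The subspace $T_{R'-c_\epsilon}\subset S_{R'}$ has codimension at most $C\epsilon D$. Both $|P|$ and $|\psi|$ are at most $CR$ on $S_{R'}\setminus\{0\}$. The mean of $P$ on $S_{R'}$ and the mean of $\psi$ on $T_{R'-c_\epsilon}$ are both $(\frac\delta{\delta+1}+o(1))R'$. For two ordered weights, $d_1$ is the difference of their determinants. These facts give
\begin{equation}\label{eq:close}
d_1(P|S_{R'},\psi|S_{R'})\le C\epsilon RD.
\end{equation}

Apply Lemma \ref{lem:vand}(1) to $H^0(\lfloor R\Theta\rfloor)$ and the $u_j$, and form the representation
$$W=\bigoplus_{i=1}^DV\otimes_{K,\iota_i}\KK$$
of $F_n$. Let $w$ be its coordinate weight. The evaluation map $M\otimes_k\KK\to W$ is equivariant and does not increase weights from $\psi$ to $w$. By the determinant identity, it is an isometric isomorphism on $T_R\otimes\KK$. So $w$ is the quotient of $\psi|S_{R'}$.

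For $R+c_\epsilon\le r\le R'$, let $w_r$ be the quotient weight of $P|S_r$ on $W$. These weights are fixed by $J_\alpha$, they decrease with $r$, and they are at most $w+c_\epsilon$. By \eqref{eq:close}, $d_1(w_{R'},w)\le C\epsilon RD$. Since $d_1$ is additive along decreasing chains, there is an $r$ in this range with
$$d_1(w_r,w_{r+c})\le C\epsilon D/\eta.$$
By Lemma \ref{lem:bar}(1), the quotient of $b_r$ lies between $w_{r+c}$ and $w_r$. The quotient of $\xi_r$ is fixed by $H_\alpha$.

Pass to the graded pieces of the flag of partial sums in $W$. On the $i$-th piece, $w_r$ and $\xi_r$ induce weights at distance at least $\sqrt d\,\ell_\alpha(u_{j(i)})$. The triangle and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq:sum}
\sqrt d\sum_{i=1}^D\ell_\alpha(u_{j(i)})\le\sqrt D\,d_2(b_r,\xi_r)+C\epsilon D/\eta.
\end{equation}

By Lemma \ref{lem:vand}(2), we may count the indices with $j(i)=j$, up to $o(D)$, by a derivative of $\Phi$ at a generic point. That derivative counts the sections gained when the permitted pole order along $E_j$ increases. By asymptotic Riemann--Roch, their proportion tends to $h_j(E_j\cdot\Theta^{\delta-1})/\Theta^\delta$. Thus \eqref{eq:gain} and \eqref{eq:sum} give
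$$\frac{Z_\alpha\cdot\Theta^{\delta-1}}{\Theta^\delta}\le\left(\frac{(1+\eta)^\delta}{(1-\epsilon)(n-2)}\right)^{1/2}+\frac{C\epsilon}\eta.$$
Since $n\ge4$, we can choose $\eta$ and then $\epsilon$ so that the right side is at most $3/4$. By (V2) and \eqref{eq:nubar},
$$\nu\le(\vol Z_\alpha)^{1/\delta}\le\tfrac34\cdot\tfrac54\,\nu.$$
This contradiction proves Theorem \ref{thm:burn}.\qed

\begin{corollary}\label{cor:curve}
Let $n\ge4$, and let $\rho_s$ be a family of representations of $F_n$ parametrized by the affine line in characteristic $p$. If the characteristic polynomial of $\rho_s(g)$ is constant for every $g$ in a proper free factor, then it is constant for every $g$.
\end{corollary}

\begin{proof}
Suppose some coefficient is nonconstant. Specialize the family to $\bar\F_p[s]$ so that it stays nonconstant. Over $\bar\F_p(s)$, every proper free factor now has torsion image, hence finite image, while $F_n$ does not.
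\end{proof}

\section{Dense orbits in positive characteristic}

Let $k_0=\bar\F_p$, let $G<\GL(V)$ be a simple algebraic group over $k_0$ acting irreducibly, and let $n\ge6$. Points are taken in an uncountable algebraically closed field.

\begin{proposition}\label{prop:charp}
Let $X\subset G^n$ be closed, $\Aut(F_n)$-invariant and defined over $k_0$. If $X$ contains a dense tuple, then it contains a tuple for which $(x_1,x_2)$ is dense.
\end{proposition}

\subsection{Generic tuples}
Choose a component of $X$ containing a dense tuple. Let $\mathcal G$ be the set of generic points over $k_0$ of this component and of its translates. They are all dense. Given $\rho\in\mathcal G$ and a free factor $H$, let $L_H$ be the Zariski closure of $\rho(H)$. A set of indices stands for the factor it generates. Call $H$ \emph{moderate} if its rank is between $2$ and $n-2$.

Multiplying $x_i$ on either side by an element of the closed group $L$ generated by the other entries keeps us in $X$. Suppose this element lies in $L^\circ$, and is either very general or algebraic over the other entries. Then the new tuple is again generic, in the same component of the fibre over those entries. So it is conjugate to $\rho$ by a field automorphism fixing the algebraic closure of their field of definition. We use this repeatedly.

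\subsection{Moderate factors have the same reductive part}
The convexity argument in the next proof is modelled on Gersten's proof \cite{Ger} that $\Aut(F_n)$ is not a CAT(0) group.

\begin{lemma}\label{lem:rank}
The groups $L_H$, for $H$ moderate, all have the same rank, and it is positive.
\end{lemma}

\begin{proof}
Let $T$ be a maximal torus of $L_{3,\dots,n}$. We claim that $\operatorname{rk}L_{1,2}\ge\dim T$.

Take independent generic points $a_1,a_2,z$ of $T$, over an algebraically closed field $k_1$ of definition of $\rho$ and $T$. We may replace $x_1,x_2$ by
$$g_1=a_1x_1,\qquad g_2=za_2x_2z^{-1}.$$
Choose a composition series of $V$ for $\langle g_1,g_2\rangle$, and let $\bar L$ be the closure of the image on $\gr V$. Being completely reducible, $\bar L$ is defined over $k_0$ in a suitable basis \cite{Mar}. All these choices are defined over a finite extension of $k_1(a_1,a_2,z)$.

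Let $\lambda$ be a cocharacter of $T$. Consider the two monomial valuations that give $(a_1,a_2,z)$ the values $(\lambda,\lambda,\pm2\lambda)$. Extend them so that they agree on elements algebraic over $k_1(a_1,a_2)$. For either valuation, let $y(s)$ be the line of weights in direction $\lambda$ through the standard weight. Then
$$g_1y(0)=y(1),\qquad g_2y(\pm2)=y(\pm2+1).$$

Let $W$ be a term of the series. The weight of a generator of $\det W$ at $y(s)$ is a convex function of $s$. Its increments $\sigma_1$ over $[0,1]$ and $\sigma_2$ over $[\pm2,\pm2+1]$ are determined by $\det(g_1|W)$ and $\det(g_2|W)$. These are products of eigenvalues, so they are algebraic over $k_1(a_1,a_2)$. Hence $\sigma_1,\sigma_2$ are the same for both valuations. One sign gives $\sigma_1\le\sigma_2$, and the other gives $\sigma_2\le\sigma_1$.

Now use the positive sign. The convex function is affine on $[0,3]$, so one Pl\"ucker coordinate of $W$ dominates throughout that interval. The corresponding echelon basis of $W$, completed by coordinate vectors, is orthogonal throughout. By induction along the series, $\gr y(s)$ is a geodesic on $[0,3]$ whose slopes are the weights of $\lambda$ on $V$.

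Its distance to the building of $\bar L^\circ$, which is convex and $\bar L$-invariant, is a convex function. This function has equal values at $0,1$ and equal values at $2,3$, so it is constant. By the flat quadrilateral theorem, the geodesic is parallel to a segment in that building, and so has the same slopes. Thus the weights of $\lambda$ are, up to order, those of a real cocharacter of $\bar L$. The cocharacter lattice of $T$ is therefore covered by finitely many subspaces of dimension at most $\operatorname{rk}\bar L$. This proves the claim.

The claim applies to every basis, and rank is monotone in $H$. So the moderate subsets of a basis all have the same rank. An elementary Nielsen move leaves some pair unchanged, so the rank does not depend on the basis. If it were zero, the moderate factors would have torsion image, hence finite image. Theorem \ref{thm:burn}, applied in rank $n-1$ and then in rank $n$, would make $\rho(F_n)$ finite.
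\end{proof}

\begin{lemma}\label{lem:red}
If $I\subset H$ are moderate factors, then $L_H^\circ=L_I^\circ R_u(L_H)$.
\end{lemma}

\begin{proof}
By comparing dimensions of reductive quotients, it suffices to treat $I$ of rank two and $H$ of rank at least four. Use a basis of $H$ extending one of $I$, and let bars denote images in $\bar L=L_H/R_u(L_H)$. Recall that only finitely many closed subgroups of $\bar L$ contain a given maximal torus.

Let $J\subset H$ be a pair of indices and let $i\ne j$ be indices in $H\setminus J$. For very general $h\in L_{J,j}^\circ$, the closed group generated by $\bar L_J$ and $\overline{x_ih}$ has dimension $\dim\bar L_{J,i}$. By Lemma \ref{lem:rank} there are finitely many possibilities for it, so one of them contains $\bar x_i\bar L_{J,j}^\circ$. Hence $\bar L_{J,j}^\circ\subset\bar L_{J,i}^\circ$. This group is therefore independent of $i$, and so normal. It contains a maximal torus, so it is $\bar L^\circ$.

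Thus any three entries generate a group whose image contains $\bar L^\circ$. We can therefore make the two entries of $I$, one after the other, independent and generic in their cosets of $\bar L^\circ$. The subgroups $Q<\bar L$ of maximal rank fall into finitely many conjugacy classes. The pairs lying in a conjugate of $Q$ form a set of dimension at most $\dim\bar L+\dim Q$. So $\dim\bar L_I=\dim\bar L$.
\end{proof}

\subsection{Moving inside a unipotent radical}

\begin{lemma}\label{lem:rigid}
Let $\rho_s\in X$, $s\in\mathbf A^1$, be a family with $\rho_1=\rho\in\mathcal G$. Suppose that only the entry $x_i$ varies, and that it stays in $x_iR_u(L_{I,i})$, where $I$ is a pair not containing $i$. Then all the $\rho_s$ are conjugate in $\GL(V)$.
\end{lemma}

\begin{proof}
Let $\mathcal A_H$ be the linear span of $L_H^\circ$. Choose a semisimple complement $\mathcal S$ to the radical of $\mathcal A_I$. By Lemma \ref{lem:red}, it is also a complement in $\mathcal A_H$ for every moderate $H\supset I$. Let $N$ be the normalizer of $\mathcal S$ in $\GL(V)$, and let $C$ be the derived group of its centralizer. Then $C$ is a product of special linear groups, and $C\cap\mathcal S^\times$ is finite.

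By the Wedderburn--Malcev theorem, $L_H\subset(1+\rad\mathcal A_H)N$. An element of $(1+\rad\mathcal A_H)\cap N$ is unipotent and centralizes $\mathcal S$, so it lies in $C$. We obtain homomorphisms $L_H\to N/C$, compatible with inclusions and trivial on unipotent radicals. Applying them to the entries of $\rho$ defines a homomorphism
$$\theta:F_n\to N/C.$$

Up to conjugation in $\GL(V)$, the pair $(\mathcal S,\theta)$ is independent of the choices. Indeed, suppose $I'$ is a pair with $|I\cup I'|\le3$. Its complement is conjugate to $\mathcal S$ by an element of $1+\rad\mathcal A_{I\cup I'}$. Computing in the moderate factors $I\cup I'\cup\{j\}$ shows that this element conjugates the two homomorphisms. A Nielsen move on indices outside $I$ does not change $\theta$. So $(\mathcal S,\theta)$ is also independent of the basis of $F_n$.

It follows that if $g$ lies in any moderate factor, some power $\rho(g)^e$ has the characteristic polynomial of an element of $\mathcal S^\times$ representing $\theta(g)^e$. Hence $\theta$ determines the eigenvalues of $\rho(g)$ up to countably many possibilities.

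For very general $s$ we have $\rho_s\in\mathcal G$, and $\rho_s$ has the same $\theta$ as $\rho$. The characteristic polynomials of elements of moderate factors therefore take countably many values on the family, and so are constant. By Corollary \ref{cor:curve}, in rank $n-1$ and then in rank $n$, all characteristic polynomials are constant. Since $\rho$ is irreducible, the lemma follows.
\end{proof}

\subsection{Rescaling part of a generator}
We now construct families to which Lemma \ref{lem:rigid} applies. Choose a pair $I$, a maximal torus $T<L_I$ algebraic over the entries in $I$, and a nontrivial cocharacter $\lambda$ of $T$. Let $U=U_\lambda$ be the subgroup of $G$ contracted by $\lambda(s)$ as $s\to0$. Let $P_\lambda$ be the opposite parabolic subgroup, so that $P_\lambda U$ is the big cell.

We use two standard facts \cite[2.1.8, 2.1.9]{CGP}. For a closed subgroup $L\supset T$ we have $L\cap P_\lambda U=(L\cap P_\lambda)(L\cap U)$. The group $L\cap U$ is connected, and it maps onto the corresponding subgroup of any quotient of $L$.

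Let $i\notin I$. Call $w\in N_G(T)\cap x_iL_{I,i}^\circ$ \emph{admissible} if $w^{-1}x_i\in P_\lambda U$. Such elements exist, because $T$ is maximal in $L_{I,i}^\circ$ and the Weyl translates of the big cell cover that group. We can then write uniquely
$$x_i=y_iu_i,\qquad y_i\in wP_\lambda,\quad u_i\in U\cap L_{I,i}.$$
Only the class of $w$ in the finite group $N_G(T)/Z_G(T)$ matters. By Lemma \ref{lem:red}, replacing $L_{I,i}$ by a larger moderate $L_H$ gives the same admissible classes.

For $s\in k_0^\times$, let $\sigma$ be conjugation by $\lambda(s)$. Let $\sigma_i\rho$ be the tuple obtained by replacing $x_i$ with $y_i\sigma(u_i)$.

\begin{lemma}\label{lem:scale}
If $\rho\in\mathcal G$, then $\sigma_i\rho\in X$.
\end{lemma}

\begin{proof}
Let $\mathcal G'$ be the set of all tuples obtained in this way, over all choices. We show that each of them can be obtained with any prescribed $I$ and $i\notin I$.

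\emph{Changing $i$.} This is a noncommutative form of Whitehead's lemma. Number four indices outside $I$ as $1,2,3,4$. The moves $u_a\mapsto u_a\sigma^e(u_b)^{\pm1}$, for $a\ne b$ and $e\in\Z$, preserve $\mathcal G$ and the admissible classes. Let $\Gamma$ be the group of transformations of $U^4$ that they generate. Each $\sigma_a$ normalizes $\Gamma$.

On any two coordinates, three such moves give the maps
$$W^e(a,b)=\big(\sigma^{-e}(b)^{-1},\ b\,\sigma^e(a)\,b^{-1}\big),$$
and one computes
$$(W^0)^{-1}W^1(a,\sigma b)=\big(b^{-1}\sigma(bab^{-1})b,\ b\big).$$
So the coset $\Gamma\sigma_1$ contains the map $u_4\mapsto u_1^{-1}\sigma(u_1u_4u_1^{-1})u_1$. Conjugate it by $W^0$ on the coordinates $1,3$. We find that $\Gamma\sigma_1$ contains
$$u_4\mapsto u_3\,\sigma(u_3^{-1}u_4u_3)\,u_3^{-1}.$$
By symmetry, so does $\Gamma\sigma_2$. Hence $\sigma_2^{-1}\sigma_1\in\Gamma$, and $\sigma_1\rho=\sigma_2\rho'$ for some $\rho'\in\mathcal G$ that differs from $\rho$ only in these two entries.

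\emph{Changing $I$.} Let $|I\cup I'|=3$, and take distinct $i,j\notin I\cup I'$. There is $g\in L_{I\cup I'}^\circ$, algebraic over the entries in $I\cup I'$, that conjugates $T$ to a chosen maximal torus of $L_{I'}$. Let $c$ be conjugation of the $i$-th entry by $g$. Let $\sigma'$ be defined using $I'$ and the conjugated data. Then, for some $\rho'\in\mathcal G$ with the same entries in $I\cup I'$,
$$\sigma_i\rho=c^{-1}\sigma'_i(c\rho)=c^{-1}\sigma'_j\rho'=\sigma'_j(c^{-1}\rho'),$$
and $c^{-1}\rho'\in\mathcal G$.

Given an elementary Nielsen move, choose $I$ and $i$ away from the indices it involves. This shows that $\mathcal G'$ is $\Aut(F_n)$-invariant. Also, the first two entries of a tuple in $\mathcal G'$ are those of a tuple in $X$.

Finally, we are free to assume from the start of this section that $X$ is the largest invariant closed set whose first two entries lie in the closure of the projection of $X$ to $G^2$. This enlargement is harmless: if that closure contains a dense pair, then so does the projection itself, at a generic point. With this choice, $\mathcal G'\subset X$.
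\end{proof}

\subsection{Proof of Proposition \ref{prop:charp}}
We first show that $u_i\in L_I$, for all $\rho\in\mathcal G$ and all choices above. By Lemma \ref{lem:red}, write $u_i=vu$ with $v\in U\cap R_u(L_{I,i})$ and $u\in U\cap L_I$. Apply Lemma \ref{lem:scale}, and then multiply on the right by $\sigma(u)^{-1}u\in L_I$. We see that replacing $x_i$ by
$$x(s)=y_i\,\lambda(s)v\lambda(s)^{-1}\,u$$
gives a tuple in $X$ for all $s\in k_0^\times$, hence for all $s\in\mathbf A^1$. Here $x(0)=y_iu$.

By Lemma \ref{lem:rigid}, some $g\in\GL(V)$ conjugates the tuple at $s=1$ to the tuple at $s=0$. This $g$ normalizes $G$ and centralizes $L_I$, and in particular $T$. The element $u_i\in U$ is characterized by
\begin{equation}\label{eq:flag}
x_i^{-1}P_{w\lambda}\,x_i=u_i^{-1}P_\lambda\,u_i.
\end{equation}
Hence $gu_ig^{-1}=u$, and so $u_i=u\in L_I$.

Let $O_\lambda$ be the closure of the $L_I^\circ$-orbit of $P_\lambda$ in its flag variety. Fix $w\in N_G(T)\cap x_iL_{I,i}^\circ$. By Lemma \ref{lem:red}, $w$ is admissible for $hx_i$ when $h\in L_I^\circ$ is very general. Applying \eqref{eq:flag} to $hx_i$ gives
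$$x_i^{-1}O_{w\lambda}\,x_i\subset O_\lambda\qquad\text{for every }\lambda.$$
As $w$ acts with finite order on cocharacters, these inclusions are equalities.

So $\rho(F_n)$ permutes the finitely many varieties $O_{\lambda'}$ with $\lambda'\in N_G(T)\lambda$. Since $\rho$ is dense and $G$ is connected, $O_\lambda$ is the whole flag variety. Its dimension is $\dim(U_\lambda\cap L_I)$, so $U_\lambda\subset L_I$. The same holds for $-\lambda$, and $U_\lambda$ and $U_{-\lambda}$ generate $G$. Hence $L_I=G$.\qed

\section{Concerning finite simple groups}\label{sec:finite}

\subsection{Uniformity in the characteristic}
Let $G$ be a split adjoint simple group over $\Z$, and fix $n\ge6$. Exhaust $\Z[G]$ by an increasing sequence of direct summands of finite rank. Call a subgroup of a geometric fibre \emph{$N$-small} if some nonzero function from the $N$-th summand, after base change, vanishes on it. Generating an $N$-small subgroup is a closed condition over $\Z$. A subgroup fails to be Zariski dense exactly when it is $N$-small for some $N$.

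Let $X_N\subset G^n$ be the closed set of tuples all of whose Nielsen transforms have $\langle x_1,x_2\rangle$ $N$-small.

\begin{proposition}\label{prop:unif}
For every $N$ there is $N'$ such that, in every characteristic, each tuple in $X_N$ generates an $N'$-small subgroup.
\end{proposition}

\begin{proof}
It suffices to show that the generic point $\rho$ of a component of $X_N$ is not dense. In characteristic $p$ this follows from Proposition \ref{prop:charp}, applied to the image of $G$ in a nontrivial irreducible representation. So suppose that $\rho$ is dense and has characteristic zero.

Suppose some trace of $\Ad\rho$ is transcendental. Then, for large $p$, the component has a point in characteristic $p$ at which this trace is transcendental and $\Ad\rho$ is absolutely irreducible. The closure of the image there has a nonzero invariant Lie algebra, so it is $G$. We have just excluded this.

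So all traces lie in a number field, and a finite index subgroup of $\Aut(F_n)$ containing $\Inn(F_n)$ preserves the class of $\Ad\rho$. By Schur's lemma, $\Ad\rho$ extends to a projective representation of this subgroup. Pass to the action on endomorphisms and induce. We obtain a complex representation of $\Aut(F_n)$ in which $\Inn(F_n)$ is not virtually solvable, contrary to Hanany's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
We may assume that the field is uncountable. The orbit closure $X$ lies in no $X_N$, so it contains a tuple with $(x_1,x_2)$ dense. We can then vary $x_3,\dots,x_n$ freely within $X$. Take any dense pair for $(x_3,x_4)$, and vary all the other entries freely. Dense pairs are Zariski dense in $G^2$, so $X=G^n$.
\end{proof}

\subsection{Escaping from subfield subgroups}
We use two results of Larsen and Pink \cite[Theorem 0.5 and \S\S2--3]{LP}, both uniform in $p$. First, if $N$ is large, every finite subgroup of $G(\bar\F_p)$ that is not $N$-small lies between $(G^\phi)'$ and $G^\phi$ for some Steinberg endomorphism $\phi$. Second, for each $N'$, the groups $(G^\phi)'$ of large enough order are not $N'$-small.

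\begin{lemma}\label{lem:subfield}
Let $N$ be large in terms of the type of $G$. Suppose that $x_1,\dots,x_n$ generate a finite simple group $S<G(\bar\F_p)$, and that $\langle x_1,x_2\rangle$ is not $N$-small. Put $J=\langle x_1,\dots,x_{n-2},x_n\rangle$. Then $S=\langle x_1,\dots,x_{n-2},x_{n-1}h\rangle$ for some $h\in J$.
\end{lemma}

\begin{proof}
The bijective endomorphisms of $G$ generate an extension of $\Z$ by the group of algebraic automorphisms. For large $N$, no nontrivial algebraic automorphism fixes $x_1$ and $x_2$. So the elements of the extension that fix them form a cyclic group, generated by a Steinberg endomorphism $\phi$. Put $G_m=G^{\phi^m}$. For some $q\ge\sqrt2$, both $|G_m|$ and $|G_m'|$ are comparable to $q^{m\dim G}$, with constants depending only on the type.

For a finite group $\Delta$ containing $x_1,x_2$, let $m(\Delta)$ be the least $m$ with $\Delta\subset G_m$. It divides every other such $m$. By Larsen--Pink, $\Delta\supset G_{m(\Delta)}'$. Put $e=m(S)$ and $f=m(J)$, so that $f\mid e$. Since $S$ is perfect, it suffices to find $h$ such that the new subgroup lies in no $G_{e/\ell}$, for $\ell$ a prime divisor of $e$.

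If $f\mid e/\ell$, this holds for every $h$, because $J\subset G_{e/\ell}$ and $S\not\subset G_{e/\ell}$. Otherwise $\ell\mid f$, and the bad $h$ lie in one coset of $J\cap G_{e/\ell}\subset G_{f/\ell}$. The total proportion of bad $h$ is therefore
$$O\big(\log(q^f)\,q^{-f\dim G/2}\big).$$
This is less than one, since $q^f$ is large when $N$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite{AG} we may assume that $n<c(r)$. So we may fix $n$ and the type of $G$, with $S=(G^\phi)'$. Choose $N$ as in Lemma \ref{lem:subfield}, and then $N'$ as in Proposition \ref{prop:unif}. If $S$ is large, it is not $N'$-small, so none of its generating tuples lies in $X_N$. By Lemma \ref{lem:subfield}, each of them is Nielsen equivalent to a tuple with a redundant entry.

Every nonabelian finite simple group has spread at least two \cite{BGK}. In such a group all redundant generating $n$-tuples, $n\ge3$, are Nielsen equivalent \cite{Gil,Ev}. This is the same argument that starts the induction in \cite{GG}.
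\end{proof}

\section{Final remarks and questions}
Theorem \ref{thm:main} does not settle the whole Wiegold conjecture. It does not cover $n=3,4,5$ or the alternating groups, and our proof gives no estimate for $C(r)$.

\subsection{Fewer generators}
The gain in \eqref{eq:gain} is $1/(n-2)$, which disappears at $n=3$. The bound $n\ge6$ enters only in Section 5, where we need moderate factors of rank four, and four entries outside a pair.

\begin{question}
Do Theorems \ref{thm:dense} and \ref{thm:burn} hold in characteristic $p$ for all $n\ge3$?
\end{question}

\subsection{Unbounded rank}
The constant in Proposition \ref{prop:ineq} depends neither on the finite group nor on the dimension of the module. The rank enters when we pass from finite groups to varieties.

\begin{question}
Is there an absolute constant $n_0$ such that $\Aut(F_n)$ is transitive on $V_n(S)$ for all $n\ge n_0$ and all finite simple groups $S$?
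\end{question}

\end{document}
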